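\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\spn}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\setlist{itemsep=0.1em, topsep=0.2em}

\title{On the size-Ramsey number of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beck conjectured, and Dellamonica proved, a formula for the order of the
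size-Ramsey number of a tree. We show that the same formula gives the
size-Ramsey number of every connected bipartite planar graph on $n$ vertices,
whatever its degrees, up to a factor of $n^{o(1)}$. This remains true in every
proper minor-closed class. For non-bipartite planar graphs, the corresponding
formula fails by a polynomial factor.
\end{abstract}

\section{Introduction}

The \emph{size-Ramsey number} $\hat r_r(H)$, introduced by Erd\H{o}s, Faudree,
Rousseau, and Schelp~\cite{EFRS}, is the least number of edges in a graph which
contains a monochromatic copy of $H$ however its edges are coloured with $r$
colours. Its order of magnitude is known for few families of graphs. One of them
is the family of trees. For a connected bipartite graph $H$ with parts $A$ and
$B$, let
\[
  \beta(H) = |A|\Delta_A + |B|\Delta_B,
\]
where $\Delta_A$ and $\Delta_B$ are the largest degrees in $A$ and $B$. Having
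shown that paths have linear size-Ramsey numbers~\cite{Beck1},
Beck~\cite{Beck2} conjectured that $\hat r_2(T) = \Theta(\beta(T))$ for all
trees $T$. Haxell and Kohayakawa~\cite{HK} came within a logarithmic factor of
this, and Dellamonica~\cite{Del} proved it.

Beyond trees, most attention has gone to graphs of bounded degree. Their
size-Ramsey numbers can be superlinear~\cite{RS, Tik}, but are linear if the
treewidth is also bounded~\cite{Berger, KLWY}. For the $n$-vertex square grid,
Clemens, Miralaei, Reding, Schacht, and Taraz~\cite{CMRST} proved the bound
$n^{3/2+o(1)}$, which Conlon, Nenadov, and Truji\'c~\cite{CNT} lowered to
$O(n^{5/4})$. Addressing a question from~\cite{KLWY}, Dragani\'c, Kaufmann,
Munh\'a Correia, Petrova, and Steiner~\cite{DKMPS} obtained the bound $\tilde
O(n^{3/2-1/(2\Delta)})$ for graphs of constant maximum degree $\Delta$ which are
planar or, more generally, exclude a fixed minor.

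We determine the size-Ramsey number of every connected bipartite graph in these
classes up to a factor of $n^{o(1)}$, with no assumption on the degrees. Call a
class $\cH$ of graphs \emph{fragile} if, for every $\eta > 0$, there are $J$ and
$w$ such that every $H \in \cH$ has vertex sets $S_1, \dots, S_J$, with each
vertex in at most $\eta J$ of them, for which every $H - S_\alpha$ has treewidth
at most $w$. This is a version of Dvo\v{r}\'ak's fractional
treewidth-fragility~\cite{Dvo}. DeVos et al.~\cite{DeVos} proved that, in a
proper minor-closed class, such sets may even be chosen to partition $V(H)$, for
any given $J$. In particular, planar graphs form a fragile class. So do the
grids of any fixed dimension.

\begin{theorem}\label{thm:main}
For every fragile class $\cH$, every $r \geq 2$, and every $\eps > 0$, the
following holds for all sufficiently large $n$. If $H \in \cH$ is a connected
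bipartite graph on $n$ vertices, then
\[
  \beta(H)/4 \leq \hat r_r(H) \leq \beta(H)\, n^{\eps}.
\]
\end{theorem}

The lower bound is Beck's. Thus, a connected bipartite planar graph of maximum
degree $\Delta$ has size-Ramsey number at most $\Delta n^{1+o(1)}$. For the grid
this reads $n^{1+o(1)}$. Our method does not remove the factor $n^{o(1)}$, so it
gives no linear bounds.

For a connected non-bipartite graph, Beck's argument gives the lower bound
$\Delta n/2$. This time, it is not always close to the truth.

\begin{theorem}\label{thm:general}\leavevmode
\begin{enumerate}[(a)]
\item For every fragile class $\cH$, every $r \geq 2$, every $\eps > 0$, and all
sufficiently large $n$, each $n$-vertex graph $H \in \cH$ with maximum degree
$\Delta \geq 1$ and chromatic number $\chi$ satisfies $\hat r_r(H) \leq
\Delta^{\lceil \chi/2 \rceil} n^{1+\eps}$.
\item For infinitely many $n$, there is a connected planar graph $H$ with $n$
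vertices and maximum degree $\Delta = \Theta(\sqrt n)$ such that $\hat r_2(H)
\geq \Delta^{21/20} n$.
\end{enumerate}
\end{theorem}

Unlike the random host graphs of~\cite{CMRST, CNT, DKMPS}, ours is explicit. Fix
vectors $e_1, \dots, e_K$ in general position in a vector space over a large
finite field, and join two points if their difference is a combination of few of
the $e_t$. Given $K$ partitions of $V(H)$, we may give each part a label from the
field and send $v$ to $\sum_t \lambda_t(v) e_t$, where $\lambda_t(v)$ is the
label of its part in the $t$th partition. If each edge is cut by few partitions,
then edges are sent to edges. Coordinate-wise embeddings of this kind are
familiar from the study of universal graphs~\cite{AC}.

The colour of an edge of the host may depend on how many of the $e_t$ it uses, so
all edges of $H$ should be cut equally often. Lemma~\ref{lem:signs} shows that
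this is essentially the only requirement imposed by colourings that depend on the
pattern of coordinates. All other colourings are handled by Ramsey's theorem and
dependent random choice. When the two parts of $H$ have different maximum
degrees, we send the vertices of one part to affine subspaces instead of points.

To find the partitions, we give each vertex a height, which plays the role of its
depth in a tree. This yields partitions which cut each edge in proportion to the
difference between the heights of its ends. We then wrap the heights around a
circle and rotate one part of $H$ against the other. Cutting by arcs of the
circle makes up exactly what the short edges lack, while leaving the longest
edges alone. This is the step that needs $H$ to be bipartite.

\section{Definitions and key lemmas}

The number of colours $r \geq 2$ is fixed throughout. We begin with some known
properties of fragile classes. Given an ordering of the vertices of a graph, $u$
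is \emph{weakly $R$-reachable} from $v$ if $u$ is the earliest vertex on some
path of length at most $R$ between $u$ and $v$. We allow $u = v$.

\begin{lemma}\label{lem:fragile}
Let $\cH$ be a fragile class.
\begin{enumerate}[(i)]
\item For every $R$ there is $w$ such that every $H \in \cH$ has an ordering in
which at most $w$ vertices are weakly $R$-reachable from any one vertex.
\item There is $\kappa$ such that every $H \in \cH$ is $\kappa$-colourable and
its edges can be partitioned into $\kappa$ forests whose components are stars and
are induced subgraphs of $H$.
\item For every $\eta > 0$ there are $J$ and $L$ such that every $H \in \cH$ has
vertex sets $S_1, \dots, S_J$, with each vertex in at most $\eta J$ of them, for
which no $H - S_\alpha$ contains a path on $L$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $H \in \cH$ contains a subdivision of $F$ in which each edge is
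replaced by a path on at most $R$ vertices. Apply the definition with $\eta =
1/(2R)$. Some $S_\alpha$ misses half of these paths, so half of the edges of $F$
form a graph of bounded treewidth. Hence, the average degree of $F$ is bounded in
terms of $R$. This says that $\cH$ has bounded expansion (see~\cite{NO}), which
is equivalent to (i) by a theorem of Zhu~\cite{Zhu}.

For (ii), take the ordering from (i) with $R = 1$ and properly colour $H$ with
$w$ colours. For $a, b \in [w]$, the edges from the vertices of colour $a$ to
their $b$th earlier neighbours form disjoint stars whose leaves all have colour
$a$. These stars are induced.

For (iii), we follow Dvo\v{r}\'ak~\cite{Dvo}. By taking unions of sets, it is
enough to treat graphs of bounded treewidth and, hence, chordal graphs of clique
number at most $w$. We show by induction on $w$ that, for each $p$, there are
$p^w$ sets, with each vertex in at most a $w/p$ fraction of them, such that
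deleting any one leaves only paths of bounded length. The case $w = 1$ is
trivial. Otherwise, split each component into breadth-first layers. It is
standard (see~\cite{KP}) that each layer has clique number at most $w-1$, and
that two vertices of a layer which are joined by a path through later layers are
adjacent. Apply induction to the disjoint union of the layers, and add to each
resulting set, in all $p$ possible ways, every $p$th layer. A path avoiding such
a set meets fewer than $p$ layers. Its vertices in the first of these form a path
in that layer, so there are boundedly many. Removing them leaves boundedly many
paths in fewer layers, and we repeat.
\end{proof}

The next lemma is a multipartite form of the dependent random choice argument of
Kostochka and Sudakov~\cite{KS}. Similar statements appear in~\cite{FSSZZ}.

\begin{lemma}\label{lem:drc}
Let $\delta, \eta > 0$ and $N, D \in \mathbb{N}$, and let $q$ be sufficiently
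large. Every $\cA \subseteq [q]^N$ with $|\cA| \geq \delta q^N$ has a non-empty
subset $\cB$ with the following property. For all $z^1, \dots, z^D \in \cB$ and
$i \in [N]$, there are at least $q^{1-\eta}$ values $y$ such that each $z^l$
remains in $\cB$ when its $i$th entry is replaced by $y$.
\end{lemma}

\begin{proof}
Fix $t > ND/\eta$. Let each of $T_1, \dots, T_N$ consist of $t$ independent
uniform elements of $[q]$, and let $\cB$ be the set of $z$ with $\prod_i (T_i
\cup \{z_i\}) \subseteq \cA$. By $N$ applications of Jensen's inequality, $\prod_i
T_i \subseteq \cA$ with probability at least $\delta^{t^N}$, in which case $\cB
\neq \emptyset$.

Given $z^1, \dots, z^D \in [q]^N$ and $i$, let $Y$ be the set of $y$ such that
$\{y\} \times \prod_{i' \neq i} (T_{i'} \cup \{z^l_{i'}\}) \subseteq \cA$ for all
$l$, with $y$ in the $i$th position. If all the $z^l$ lie in $\cB$, then $T_i
\subseteq Y$ and every $y \in Y$ is a valid replacement. Since $Y$ is independent
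of $T_i$, the probability that $T_i \subseteq Y$ and $|Y| < q^{1-\eta}$ is at
most $q^{-\eta t}$. The property therefore fails with probability at most
$Nq^{ND-\eta t} = o(1)$.
\end{proof}

We use two results about product spaces. The first is a special case of a theorem
of H\k{a}z\l{}a, Holenstein, and Mossel~\cite[Theorem~3.2]{HHM}. Our two
conditions on the support imply their conditions $\alpha(\mathcal P) > 0$ and
$\rho(\mathcal P) < 1$.

\begin{theorem}\label{thm:hhm}
Let $\Sigma$ be a finite set and let $\mathcal P$ be a distribution on
$\Sigma^\ell$ whose marginals all equal $\pi$. Suppose that its support contains
all constant vectors and, for each $i \in [\ell]$, contains $|\Sigma|$ distinct
vectors which agree outside the $i$th entry. Then for every $\delta > 0$ there is
$\gamma > 0$ such that the following holds for every $K$ and every $E \subseteq
\Sigma^K$ with $\pi^K(E) \geq \delta$. If $X_1, \dots, X_K$ are independent
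samples from $\mathcal P$, then, with probability at least $\gamma$, we have
$(X_1(i), \dots, X_K(i)) \in E$ for all $i \in [\ell]$.
\end{theorem}

The second is Friedgut's junta theorem~\cite{Fri}, in its form for general
product spaces~\cite[Section~10.3]{OD}. A coordinate of a point is
\emph{pivotal} for an event if changing that coordinate alone can change whether
the event holds.

\begin{theorem}\label{thm:junta}
For all $\theta, I, \xi > 0$, there is $T$ such that the following holds. Let
$\Omega$ be a finite probability space whose atoms have probability at least
$\theta$. If the expected number of pivotal coordinates for $\cU \subseteq
\Omega^K$ is at most $I$, then $\cU$ differs by a set of measure at most $\xi$
from an event which depends on at most $T$ coordinates.
\end{theorem}

A \emph{row} on a graph is a partition of a subset of its vertices into
non-empty \emph{cells}. The remaining vertices are \emph{wild} in that row. A row
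\emph{cuts} an edge if the ends of the edge lie in two different cells. A
sequence of rows is \emph{$(j,c)$-balanced} if every edge is cut by exactly $j$
rows and one of the following holds:
\begin{itemize}
\item $c = 0$ and no vertex is ever wild. We then put $A = \emptyset$, let $B$ be
the whole vertex set, and orient the edges according to some linear order.
\item $c \geq 1$, the graph is bipartite with parts $A$ and $B$, each vertex of
$A$ is wild in exactly $c$ rows, and no vertex of $B$ is ever wild. We then
orient the edges from $A$ to $B$.
\end{itemize}
A function $g$ from the vertices to $[m] \cup \{*\}$ which takes the value $*$
only on $A$ defines a row, whose cells are the non-empty sets $g^{-1}(i)$, $i \in
[m]$. The \emph{sign} under $g$ of an edge oriented from $u$ to $v$ is $*$ if
$g(u) = *$ and is the sign of $g(v) - g(u)$ otherwise. A sequence of $K$ such
functions thus gives each edge a \emph{sign vector} in $\{-,0,+,*\}^K$. The
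\emph{reverse} of $g$ is obtained by replacing each value $i \in [m]$ by $m+1-i$.

\begin{lemma}\label{lem:signs}
Let $F$ be a graph with at least one edge, let $m \geq |V(F)| + 2$, and let $f_1,
\dots, f_k \colon V(F) \to [m] \cup \{*\}$ be $(j,c)$-balanced. Let $M$ be
sufficiently large and $K = (k+1)M$. For every $r$-colouring of
$\{-,0,+,*\}^K$, there are $g_1, \dots, g_K \colon V(F) \to [m] \cup \{*\}$,
taking the value $*$ only on $A$, and disjoint sets $I_1, \dots, I_k \subseteq
[K]$ of order $M$ such that
\begin{enumerate}[(i)]
\item $g_t$ is $f_i$ or its reverse whenever $t \in I_i$, and
\item the sign vectors of all edges of $F$ have the same colour.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the $g_t$ independently. With probability $1 - 1/(2k+2)$, take a
uniformly random $f_i$ and reverse it with probability $1/2$. Otherwise, take a
\emph{free} function, as defined below. Each $i$ is chosen $(1 + 1/(2k))M$ times
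in expectation, so (i) can be satisfied with probability $1 - o(1)$ as $M \to
\infty$. This remains true if we alter the free functions and a bounded number of
the others.

Suppose first that $c = 0$. Let a free function be a uniformly random map $V(F)
\to [m]$. By balance, the signs of all edges have the same distribution on
$\{-,0,+\}$. Constant, increasing, and decreasing maps give all edges the same
sign. For an edge $uv$, the maps which equal $3$ outside $\{u,v\}$ and send
$(u,v)$ to $(1,2)$, $(1,1)$, or $(2,1)$ give $uv$ all three signs and agree on
every other edge. So Theorem~\ref{thm:hhm}, applied to a colour class of measure
at least $1/r$, shows that (ii) holds with probability bounded away from zero.

Now suppose that $c \geq 1$. For $x \in A$, an \emph{$x$-function} is one which
equals $*$ on $A \setminus \{x\}$. A free function is obtained by choosing $x \in
A$ uniformly and then a uniformly random $x$-function. Let $\Omega$ be the
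resulting probability space, in which each outcome remembers how it was
generated, and let $\theta$ be the least probability of an outcome. Again, the
signs of all edges have the same distribution $\pi$, and $\pi$ gives probability
at least $\theta$ to each of the four signs. Given a set $E$ of sign vectors, say
that $x$ is \emph{$E$-fixable} if the $x$-functions in the sequence can be
replaced by other $x$-functions so that every edge at $x$ has its sign vector in
$E$. Such a replacement does not affect the signs of any other edges. It is
therefore enough to make all $x \in A$ fixable for one colour class.

\begin{claim}\label{cl:fix}
For every $\xi > 0$ there is $T(\xi)$ such that, for every $K'$, every $E'$ with
$\pi^{K'}(E') \geq 1/(2r)$, and every $x \in A$, there is a set $R \subseteq
[K']$ of order at most $T(\xi)$ with the following property. Conditional on $g_t$
being an $x$-function for all $t \in R$, the vertex $x$ is $E'$-fixable in $g_1,
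\dots, g_{K'}$ with probability at least $1 - \xi$.
\end{claim}

Let us first deduce the lemma. Write $A = \{x_1, \dots, x_a\}$. For $i = a,
\dots, 1$, let $\xi_i = \theta^{T_{i+1} + \dots + T_a}/(2a)$ and $T_i =
T(\xi_i)$, and put $T = \sum_i T_i$. Let $E$ be a colour class with $\pi^K(E)
\geq 1/r$. If prescribing the signs in at most $T$ coordinates can reduce the
conditional measure of $E$ to less than half its current value, then some other
choice of signs there multiplies it by at least $1 + \theta^T/2$. In that case,
we fix the latter choice and repeat. This stops after boundedly many steps. In
each fixed coordinate, we use a function which is constant on $A$, constant on
$B$, and gives every edge the prescribed sign. Let $E_0$ be the corresponding
section of $E$ in the remaining coordinates. It has conditional measure at least
$1/(2r)$ however we prescribe at most $T$ further signs.

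We now choose disjoint sets $R_1, \dots, R_a$ of remaining coordinates. To obtain
$R_i$, apply Claim~\ref{cl:fix} to $x_i$, $\xi_i$, and the section of $E_0$ in
which all coordinates of $R_1 \cup \dots \cup R_{i-1}$ are $*$. Sample the $g_t$
conditional on $g_t$ being an $x_i$-function for all $i$ and all $t \in R_i$. The
edges at $x_i$ do then have sign $*$ on $R_1 \cup \dots \cup R_{i-1}$, while the
conditions on the later sets have probability at least $\theta^{T_{i+1} + \dots +
T_a}$. Hence, $x_i$ fails to be $E_0$-fixable with probability at most $1/(2a)$.
With probability at least $1/2$, all vertices of $A$ are fixable, as required.

It remains to prove the claim. Let $W = \{t : g_t(x) = *\}$. With probability at
least $1/(4r)$, the measure of $E'$ conditional on having $*$ exactly on $W$ is
at least $1/(4r)$. Given $W$, the other coordinates are independent. In each of
them, the signs of the edges at $x$ have equal marginals and take every
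combination of values in $\{-,0,+\}$ with positive probability. By
Theorem~\ref{thm:hhm}, all edges at $x$ have their sign vectors in $E'$ with
probability at least some $\gamma > 0$ which does not depend on $K'$ or $E'$.

Now replace each $x$-function by a blank, independently with probability $s$. Let
$\cU$ be the event that the blanks can be filled with $x$-functions so that all
edges at $x$ have their sign vectors in $E'$, and let $u(s)$ be its probability.
Every function gives the edges at $x$ the same signs as some $x$-function does.
So $\cU$ is preserved when any entry is made blank, and $u(s) \geq \gamma$.
Moreover, if $t$ is pivotal, then $\cU$ holds with a blank at $t$ and fails with
some $x$-function at $t$. Differentiating coordinate by coordinate therefore
gives
\[
  u'(s) \geq \theta \sum_t \mathbb{P}(t \text{ is pivotal}).
\]
Choose $s \in [1/3, 2/3]$ with $u'(s) \leq 3$. By Theorem~\ref{thm:junta}, $\cU$
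differs by at most $\xi\gamma/2$ from an event which depends on a bounded set $R$
of coordinates. We may assume that $\xi < 1$, so this event has probability at
least $\gamma/2$. Hence, $\cU$ has probability at least $1 - \xi$ conditional on
some assignment to $R$. Making all of $R$ blank and raising $s$ to $1$ can only
increase this probability, which proves the claim.
\end{proof}

We can now state our embedding lemma. Cells from different rows are regarded as
distinct. Two sets of vertices \emph{touch} if they intersect or are joined by an
edge. A row \emph{separates} a vertex $v$ from a set $U$ if $v$ lies in a cell of
the row which is disjoint from $U$.

\begin{lemma}\label{lem:embed}
For all integers $k, j, c, d, p, D \geq 0$, the following holds for all
sufficiently large real $Q$. Suppose that $H$ has at least one edge and has a
sequence of $k$ rows such that:
\begin{enumerate}[label=\textup{(A\arabic*)}]
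\item\label{A1} the sequence is $(j,c)$-balanced, with $|A| \leq Q^{d-c}$ and
$|B| \leq Q^d$;
\item\label{A2} the cells and the vertices of $H$, the latter viewed as
singletons, can be put in one list in which each item touches at most $D$ earlier
items and each vertex comes after all cells containing it;
\item\label{A3} for every non-empty $U \subseteq V(H)$ and every $t \geq 0$, at
most $|U|Q^{t+p}$ vertices are separated from $U$ by at most $t$ rows.
\end{enumerate}
Then $\hat r_r(H) \leq Q^{d+j+2p+9}$.
\end{lemma}

\begin{proof}
Append $p+3$ \emph{private} rows, each of which partitions $V(H)$ into
singletons. We now have $k' = k+p+3$ rows, and each edge is cut by $j' = j+p+3$
of them. By \ref{A2}, the cells of each row can be coloured from $[D+1]$ so that
touching cells get different colours. Let $\tau(v) \in ([D+1] \cup \{*\})^{k'}$
record the colours of the cells containing $v$, with $*$ where $v$ is wild. Let
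$F$ be the image of $H$ under $\tau$. The coordinate functions $f_1, \dots,
f_{k'}$ are $(j',c)$-balanced on $F$. Put $m = (D+2)^{k'} + 2$. There are only
finitely many possibilities for $F$, so we can fix $M$ for which
Lemma~\ref{lem:signs} applies to all of them. Let
\[
  K = (k'+1)M, \qquad d' = d+p+4, \qquad \eta = 1/d',
\]
and let $q$ be a prime with $Q^{1/M} \leq q \leq 2Q^{1/M}$.

\medskip\noindent\emph{The host graph.}
Take $e_1, \dots, e_K$ on the moment curve in $\F_q^{d'M}$, so that any $d'M$ or
fewer of them are linearly independent. For $W \subseteq [K]$, write $\spn W$ for
the span of $\{e_t : t \in W\}$. The vertices of $G$ are the pairs $(W, X)$ where
$X$ is a coset of $\spn W$. We identify those with $W = \emptyset$ with points. A
point $y$ is joined to every other vertex $(W,X)$ such that $y \in X + \spn I$
for some $I$ of order at most $(j'+1)M$. Then
\[
  e(G) \leq 4^K q^{(d'+j'+1)M} \leq Q^{d'+j'+2} = Q^{d+j+2p+9}.
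\]

Fix an $r$-colouring of $G$ and a linear order on $\F_q$. To each triple $(W, z,
z')$ with $z, z' \in \F_q^K$, associate the two vertices $(W, \sum_t z_te_t +
\spn W)$ and $\sum_t z'_te_t$. Give the triple the colour of the edge between
them, or colour $1$ if there is no such edge. The sign vector of the triple has
$*$ on $W$ and records elsewhere whether $z'_t$ is smaller than, equal to, or
larger than $z_t$. Call a box $Z_1 \times \dots \times Z_K \subseteq \F_q^K$
\emph{canonical} if, for $z$ and $z'$ in the box, the colour depends only on the
sign vector.

For a given sign vector, the colour is determined by a set of one or two elements
from each $Z_t$. Applying the product Ramsey theorem~\cite[Section~5.1]{GRS} once
for each sign vector, we see that every box whose sides have some large constant
order contains a canonical box with sides of order $m$. By averaging, there is an
$r$-colouring $\psi$ of $\{-,0,+,*\}^K$ which is induced by at least $\delta
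q^{Km}$ of these canonical boxes, where $\delta > 0$ does not depend on $q$.
Listing each side in increasing order, we view these boxes as a set $\cA
\subseteq \F_q^{[K] \times [m]}$. Let $g_1, \dots, g_K$ and $I_1, \dots, I_{k'}$
be given by Lemma~\ref{lem:signs} for $\psi$. Let $\Pi$ be the union of the sets
$I_i$ belonging to the private rows.

\medskip\noindent\emph{Labelling.}
A \emph{token} is a pair $(t,P)$. If $t \in I_i$, then $P$ is any cell of the
$i$th row. For the $M$ other values of $t$, it is any cell of the row defined by
$g_t \circ \tau$. In both cases $g_t \circ \tau$ is constant on $P$, and we call
$(t, g_t(\tau(P))) \in [K] \times [m]$ the \emph{slot} of the token. The tokens
meeting any one edge of $H$ have distinct slots. List first the tokens with $t
\notin \bigcup_i I_i$ and then the others in the order given by \ref{A2}, with
the private tokens of a vertex in the place of that vertex. Each token touches at
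most $D' = Mm + (D+1)K$ earlier ones. Let $\cB \subseteq \cA$ be given by
Lemma~\ref{lem:drc} with $2^{D'}$ as $D$.

We label the tokens in order with elements of $\F_q$, maintaining the following
condition: for each edge of $H$, some element of $\cB$ has the label of every
labelled token meeting that edge in the slot of that token. Call a label for the
next token \emph{admissible} if it preserves this condition. The edges meeting
the token give rise to at most $2^{D'}$ different sets of labelled tokens, none
of which uses its slot. Choosing an element of $\cB$ for each such set and using
Lemma~\ref{lem:drc}, we see that there are always at least $q^{1-\eta}$
admissible labels.

For $v \in V(H)$, let $W_v = \{t : g_t(\tau(v)) = *\}$. For $t \notin W_v$, let
$\lambda_t(v)$ be the label of the token $(t,P)$ with $v \in P$. Define
\[
  \phi(v) = (W_v, X_v), \qquad
  X_v = \sum_{t \notin W_v} \lambda_t(v) e_t + \spn{W_v}.
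\]
Suppose that $\phi$ is injective. Each edge of $H$ has an end which is sent to a
point, and its ends have different labels in at most $j'M + M$ coordinates. So it
is sent to an edge of $G$. Its labels come from a single box in $\cA$, so the
colour of this edge is the value of $\psi$ on the sign vector of the
corresponding edge of $F$. Hence, $\phi$ gives a monochromatic copy of $H$.

\medskip\noindent\emph{Injectivity.}
For $v \in A$ we have $0 < |W_v| \leq (c+1)M$, and we put $d_v = d-c \geq 0$. For
$v \in B$ we have $W_v = \emptyset$, and we put $d_v = d$. In both cases, $W_v
\cap \Pi = \emptyset$ and
\begin{equation}\label{eq:room}
  |W_v| + |\Pi| + d_vM \leq d'M.
\end{equation}
Call $u$ and $v$ \emph{rivals} if $W_u = W_v$ and $X_u + \spn\Pi = X_v +
\spn\Pi$. This is an equivalence relation which depends only on the labels of
non-private tokens. We choose each of these labels uniformly at random among the
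admissible ones.

When we reach the private tokens of $v$, all its other tokens have labels. By
\eqref{eq:room}, each earlier rival $u$ forbids exactly one value of
$(\lambda_t(v))_{t \in \Pi}$, namely the one which would give $\phi(v) =
\phi(u)$. We label the private tokens one at a time, always taking the admissible
label which agrees with the fewest of the forbidden vectors that are still
possible. Each step divides their number by at least $q^{1-\eta}$, and
\[
  q^{(1-\eta)|\Pi|} \geq Q^{(1-\eta)(p+3)} > Q^{p+2}.
\]
So $\phi$ is injective provided that every class of rivals has order at most
$Q^{p+2}$.

To check this, let $f = d+1$ and consider vertices $v_0, \dots, v_f$, not
necessarily distinct, which all have the same set $W_v$. Write $d_0 = d_{v_0}$,
and let $t_l$ be the number of the original $k$ rows which separate $v_l$ from
$\{v_0, \dots, v_{l-1}\}$. That $v_l$ is a rival of $v_0$ is a system of linear
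equations in the non-private labels. It involves $t_lM$ tokens which do not occur
in the systems for $v_1, \dots, v_{l-1}$, and their coefficients are distinct
vectors $e_t$, taken modulo $\spn{W_{v_0} \cup \Pi}$. By \eqref{eq:room}, the $f$
systems together have rank at least $M\sum_l \min(t_l, d_0)$.

After Gaussian elimination, a system of rank $\rho$ expresses $\rho$ of the
labels in terms of earlier ones, so it holds with probability at most
$q^{-(1-\eta)\rho}$. Since $\eta d_0 \leq 1$, the vertices $v_0, \dots, v_f$ are
all rivals with probability at most $\prod_l Q^{1-\min(t_l,d_0)}$. Given $v_0,
\dots, v_{l-1}$, there are at most $Q^{d_0}$ choices for $v_l$ by \ref{A1}, so
\ref{A3} gives
\[
  \sum_{v_l} Q^{-\min(t_l,d_0)} \leq 1 + \sum_{t=0}^k fQ^{t+p}Q^{-t}
  \leq (k+2)fQ^p.
\]
The expected number of sequences of $f+1$ rivals is therefore at most
$2Q^d((k+2)fQ^{p+1})^f$, which is less than $Q^{(p+2)f}$ for large $Q$. Hence, in
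some outcome, every class of rivals has order at most $Q^{p+2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

For completeness, we recall Beck's argument for the lower bound. Suppose that
$e(G) < |A|\Delta_A/2$. The set $U$ of vertices of degree at least $\Delta_A$
then has fewer than $|A|$ elements. Colour the edges leaving $U$ red and all
others blue. In any copy of $H$, some vertex of $A$ lies in $U$. If the copy is
monochromatic, then connectivity forces all of $A$ into $U$, which is impossible.
The same applies to $B$, so $\hat r_r(H) \geq \beta(H)/4$.

For the upper bound, we construct rows satisfying the conditions of
Lemma~\ref{lem:embed}. Assume that $\Delta_A \geq \Delta_B$ and fix an integer
$\ell \geq 12/\eps$. Take $\kappa$ from Lemma~\ref{lem:fragile}(ii), and take $J$,
$L$, and $S_1, \dots, S_J$ from Lemma~\ref{lem:fragile}(iii) with $\eta =
1/(2\kappa\ell)$. We may assume that $L \geq 3$ and, by repeating the sets, that
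$J$ is even. Take $w$ and an ordering of $V(H)$ from Lemma~\ref{lem:fragile}(i)
with $R = 2L$, and let $R(u)$ be the set of vertices which are weakly
$2L$-reachable from $u$. Put
\[
  C = 2w+2, \qquad Z = n^{1/\ell}, \qquad Q = Z^{1/J}.
\]

\medskip\noindent\emph{Heights.}
Define the \emph{mass} $\mu$ on $V(H)$ by
\[
  \mu(v) = 1 + \frac1C \Big( \sum_{u \,:\, v \in R(u)} \mu(u)
  + \sum_{u \in N(v)} \frac{\mu(u)}{\deg(u)} \Big).
\]
The matrix on the right is non-negative and has column sums at most $(w+1)/C =
1/2$. So there is a solution with $\mu \geq 1$ and $\mu(V(H)) \leq 2n$. The
\emph{height} of $v$ is the integer $h(v) \in \{0, \dots, \ell\}$ for which
\[
  2nZ^{-h(v)-1} < \mu(v) \leq 2nZ^{-h(v)}.
\]
For each edge $uv$, we have $\mu(u) \leq C\deg(u)\mu(v)$. As $C \leq Z$ for large
$n$, this gives
\begin{equation}\label{eq:lip}
  h(v) - h(u) \leq \lceil \log_Z \deg(u) \rceil + 1.
\end{equation}
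Let $a = \lceil \log_Z \Delta_A \rceil + 2$ and $b = \lceil \log_Z \Delta_B
\rceil + 1$, so that $1 \leq a-b \leq \ell+1$. Every edge $xy$ with $x \in A$ and
$y \in B$ satisfies $-b \leq h(y) - h(x) \leq a$. Let $\delta(xy) \in [0,b]$ be
the distance from $h(y) - h(x)$ to the interval $[0, a-b]$.

\medskip\noindent\emph{Rows.}
We use three kinds of rows. First, for each $i \in [2\ell+1]$ and $\alpha \in
[J]$, there is a \emph{level row} at level $i$. Its wild vertices are the $x \in
A$ with $h(x) < i \leq h(x)+a-b$. All other vertices of height less than $i$, if
there are any, form one \emph{default} cell. The remaining cells are the
components of $H[\{v : h(v) \geq i\}] - S_\alpha$ and the single vertices of
$S_\alpha$ of height at least $i$.

Each vertex of $A$ is wild in exactly $c = J(a-b)$ level rows. For an edge $xy$,
there are exactly $\delta(xy)$ levels at which $x$ is not wild and precisely one
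end is in the default cell. The edge is cut by all $J$ rows at each such level.
Any other level row which cuts it has $i \leq \ell$ and has $x$ or $y$ in
$S_\alpha$. So $xy$ is cut by $J\delta(xy) + \nu(xy)$ level rows, where $0 \leq
\nu(xy) \leq \nu_0 := \lfloor J/\kappa \rfloor$.

Second, place each $x \in A$ at $h(x) - b$ and each $y \in B$ at $h(y)$ in
$\Z_{a+b}$. For each of the $a+b$ arcs of $b$ consecutive residues, take $J/2$
copies of the \emph{circle row} which splits $V(H)$ into the vertices in the arc
and the rest. The ends of an edge $xy$ differ by $s = h(y)-h(x)+b \in [0,a+b]$,
so the number of arcs containing both is
\[
  \max(b-s, 0) + \max(s-a, 0) = \delta(xy).
\]
Each end lies in $b$ arcs, so $xy$ is cut by $J(b - \delta(xy))$ circle rows.

Third, for each of the $\kappa$ forests from Lemma~\ref{lem:fragile}(ii) and each
$i \in [\nu_0]$, there is a \emph{star row}. Its cells are the components of the
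spanning subgraph of $H$ formed by the edges $e$ of that forest with $\nu(e) \geq
i$. Since the stars are induced, each edge $e$ is cut by exactly $\kappa\nu_0 -
\nu(e)$ star rows.

Altogether, the rows are $(j,c)$-balanced with $j = Jb + \kappa\nu_0 \leq
J(b+1)$, and their number $k$ is bounded independently of $n$ and $H$. Condition
\ref{A1} holds if $d$ is the least integer with $Q^d \geq \max(|B|, |A|Q^c)$, and
this $d$ is bounded too.

\begin{claim}\label{cl:conditions}
Conditions \ref{A2} and \ref{A3} hold with $D = 2k + (k+1)w$ and $p = J+1$.
\end{claim}

Given the claim, the theorem follows quickly. Indeed, $Z^b \leq \Delta_BZ^2$ and
$Z^a \leq \Delta_AZ^3$, so
\[
  Q^{d+Jb} \leq Q \max(|B|Z^b, |A|Z^a) \leq \beta(H) Q^{3J+1}.
\]
The parameters of Lemma~\ref{lem:embed} take only finitely many values, while $Q
\to \infty$ with $n$. Hence,
\[
  \hat r_r(H) \leq Q^{d+j+2p+9} \leq \beta(H) Q^{6J+12} \leq \beta(H) Z^{12}
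  \leq \beta(H)\, n^\eps.
\]

\begin{proof}[Proof of Claim~\ref{cl:conditions}]
Start the list with the default cells and the cells of the circle rows, of which
there are at most $2k$ in total. Every other cell, and every single vertex,
induces a connected graph of diameter less than $L$. Call the earliest vertex of
such an item its \emph{root}. List these items by their roots, placing each vertex
after the cells of which it is the root. Then each vertex comes after all cells
containing it. If an item with root $v$ touches an earlier item with root $u$,
then their union contains a path which shows that $u \in R(v)$. Each vertex is
the root of at most $k+1$ items, so \ref{A2} follows.

Let $P$ be a non-default cell of a level row at level $i$. Its root $v$ lies in
$R(u)$ for every $u \in P$, so
\begin{equation}\label{eq:mass}
  \mu(P) \leq C\mu(v) \leq 2CnZ^{-i}.
\end{equation}
Now suppose that a vertex $v$ is separated from $U$ by at most $t$ rows. Let $i$
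be the largest level in $[1, h(v)]$ at which some cell containing $v$ meets $U$,
or $i = 0$ if there is none. All rows at the levels $i+1, \dots, h(v)$ separate
$v$ from $U$. Thus $J(h(v) - i) \leq t$ and
\[
  \mu(v) > 2nZ^{-h(v)-1} \geq 2nZ^{-i}Q^{-t-J}.
\]
For a given $i \geq 1$, all such vertices lie in the at most $J|U|$ non-default
cells at level $i$ which meet $U$. By \eqref{eq:mass}, there are at most
$CJ|U|Q^{t+J}$ of them. The same bound holds for $i = 0$, as the total mass is at
most $2n$. Summing over $i$ and using $(\ell+1)CJ \leq Q$ gives \ref{A3}.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

\begin{proof}[Proof of part (a)]
We follow Section~\ref{sec:main}, with different circle rows. Let $g = \lceil
\chi/2 \rceil \leq \kappa$. Take $\ell \geq (2\kappa+9)/\eps$, make $J$ divisible
by $2\binom{2g}{g}$, and put $b = \lceil \log_Z \Delta \rceil + 1$. Define the
heights as before. For an edge $uv$, now let $\delta(uv) = |h(u) - h(v)|$, which
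is at most $b$ by \eqref{eq:lip}. Define the level rows as before, but with no
wild vertices. They cut each edge $e$ exactly $J\delta(e) + \nu(e)$ times, where
$0 \leq \nu(e) \leq \nu_0$, and we take the corresponding star rows.

Properly colour $H$ with $2g$ colours. For each set $\Gamma$ of $g$ colours,
place $v$ at $h(v) + b \in \Z_{2b}$ if its colour is in $\Gamma$ and at $h(v)$
otherwise. For each $\Gamma$ and each arc of $b$ consecutive residues, take
$(2g-1)J/(2\binom{2g}{g})$ copies of the corresponding circle row. If $\Gamma$
contains the colour of exactly one end of $e$, as a $g/(2g-1)$ fraction of these
sets do, then $2(b-\delta(e))$ arcs cut $e$. Otherwise, $2\delta(e)$ arcs cut it.
So the number of circle rows cutting $e$ is
\[
  J\big(g(b-\delta(e)) + (g-1)\delta(e)\big) = J(gb - \delta(e)).
\]
The rows are therefore $(j,0)$-balanced with $j \leq J(gb+1)$. The proof of
Claim~\ref{cl:conditions} is unchanged, so Lemma~\ref{lem:embed} with $d = \ell
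J$ gives
\[
  \hat r_r(H) \leq nZ^{gb}Q^{3J+11} \leq n\Delta^gZ^{2g+9} \leq \Delta^g
  n^{1+\eps}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of part (b)]
Let $s$ be large and take the rooted tree of depth two in which every non-leaf
has $s$ children. Form $H$ by replacing each vertex by a \emph{pair} of adjacent
vertices and each edge by a complete bipartite graph between the two pairs. Since
$H$ is obtained by repeatedly gluing copies of $K_4$ along single edges, it is
planar. It has $n = 2(1+s+s^2)$ vertices and maximum degree $\Delta = 2s+3$.

Let $D = s^{20/19}$ and $K = s^{1/18}/2$. We show that $\hat r_2(H) \geq nD/2$,
which exceeds $\Delta^{21/20}n$ for large $s$. Let $G$ have fewer than $nD/2$
edges and no isolated vertices, so that $|V(G)| \leq s^4$. The set $U$ of
vertices of degree greater than $D$ has fewer than $n$ elements. From now on, all
neighbourhoods are taken in $G' = G - U$. Call $u, v \in V(G')$ \emph{similar} if
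$|N(u) \cap N(v)| \geq s/K^3$.

Given at most $s^{13}$ subsets of $V(G')$, each of order at least $\theta$, where
$1 \leq \theta \leq s$, there is a set which meets them all and contains $O(D\log
s/\theta)$ neighbours of each vertex. Indeed, by the Chernoff bound, a random set
of density $\min(1, 20\log s/\theta)$ will do. As $D\log s = o(Ks)$, we obtain
sets $S$ and $S'$ such that:
\begin{itemize}
\item $S$ contains at most $K$ neighbours of each vertex. It meets every set of
order at least $s/2$ which has the form $N(x) \cap N(y)$ or $\{z \in N(x) \cap
N(y) : z \text{ is not similar to } u\}$.
\item $S'$ contains at most $K^4$ neighbours of each vertex and a common
neighbour of any two similar vertices.
\end{itemize}
For $u \in S$, let $Y(u)$ be the union of the sets $N(u')$ with $u' \in N(u) \cap
S'$. Then $Y(u)$ contains every vertex similar to $u$, and $|Y(u)| \leq K^4D \leq
K^5s$. Each vertex lies in at most $K^5$ of the sets $Y(u)$.

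Colour red all edges leaving $U$. Colour an edge of $G'$ red if, for some $u, v
\in S$, it lies within a set $N(u) \cap N(v)$ of order less than $s/K^3$ or
within a set $Y(u) \cap N(v)$ of order less than $s/K^7$. Colour all other edges
blue.

The red degrees in $G'$ are at most $K^2 \cdot s/K^3 + K^6 \cdot s/K^7 < s$.
There are no red edges inside $U$, so in a red copy of $H$ every pair would have
a vertex in $G'$. Such a vertex in the root pair would have $s$ red neighbours in
$G'$. Hence, there is no red copy.

A blue copy of $H$ must lie in $G'$, since $H$ is connected and $|U| < n$. For
each non-leaf pair $xy$ of such a copy, choose $u(xy) \in S \cap N(x) \cap N(y)$.
Fewer than $s/2$ common neighbours of $x$ and $y$ lie outside $Y(u(xy))$.
Otherwise, some $v \in S \cap N(x) \cap N(y)$ would not be similar to $u(xy)$,
and $xy$ would be red.

Let $u$ be the vertex chosen for the root pair. Then at least $s/2$ of the child
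pairs $e$ of the root lie within $Y(u)$. Each such $e$ is a blue edge within
$Y(u) \cap N(u(e))$, so this set has order at least $s/K^7$. By double counting,
at most $K|Y(u)|/(s/K^7) \leq K^{13}$ vertices of $S$ can occur as $u(e)$. On the
other hand, $Y(u(e))$ contains at least $3s/2$ of the $2s$ vertices in the child
pairs of $e$, and these vertices are different for different $e$. Thus $3s^2/4
\leq K^{13} \cdot K^5s = s^2/2^{18}$, a contradiction.
\end{proof}

\end{document}
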